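\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand\leq{\leqslant}\renewcommand\geq{\geqslant}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\Qb{{\overline\Q}}
\newcommand\cO{\mathcal O}
\newcommand\cL{\mathcal L}
\newcommand\cX{\mathcal X}
\newcommand\p{\mathfrak p}
\newcommand\End{\operatorname{End}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Res{\operatorname{Res}}
\newcommand\res{\operatorname{res}}
\newcommand\dv{\operatorname{div}}
\newcommand\dR{\mathrm{dR}}
\newcommand\dd{\mathrm d}
\newcommand\Nm{\mathrm N}

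\subjclass[2020]{Primary 11G10, Secondary 11G30, 14H51, 14F30}

\title{The gonality of curves with modular Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a curve of genus $g$ over a number field $K$ whose Jacobian has real
multiplication defined over $K$. We prove that the gonality of $X$ is greater than
$g/(400q^2)$, where $q$ is the norm of any unramified prime of good reduction not dividing $6$.
There is a similar bound for strongly modular Jacobians. Thus the linear growth of the
gonality, known for modular curves and for the curves they dominate, is forced by the
modularity of the Jacobian alone once a prime of good reduction is fixed.

In the last section we treat hyperelliptic curves, for which the bound takes the same form as
Ogg's bound for $X_0(N)$. For instance, a hyperelliptic curve over $\Q$ with good reduction
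at $3$ whose Jacobian is a quotient of some $J_0(N)$ has genus at most $11$.
\end{abstract}
\maketitle

\section{Introduction}

Curves will be smooth, projective and geometrically connected. The \emph{gonality} of a curve
is the least degree of a nonconstant map to $\PP^1$ over an algebraic closure of the base
field. For an abelian variety $B/K$ we write $\End_K(B)$ for the $\Q$-algebra of its
endomorphisms up to isogeny defined over $K$. A prime of a number field is called unramified
if it is unramified over $\Q$.

Let $A_f/\Q$ be the abelian variety attached to a newform $f$ of weight two.
Guitart and Quer \cite{GQ} call an abelian variety $B$ over a number field $K$
\emph{strongly modular} if $L(B/K;s)$ is, up to finitely many Euler factors, a product of
$L$-functions of newforms. They characterize these varieties, and they ask for ways of
constructing them that make no use of modular forms. The usual way, and the one followed in
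their examples, is to write down a curve whose Jacobian has many endomorphisms. For newforms
of trivial character the structure needed is the following.

\begin{definition}
An abelian variety $B/K$ has \emph{real multiplication over $K$} if it is $K$-isogenous to a
product of varieties $B_i$ such that $\End_K(B_i)$ contains a totally real field of degree
$\dim B_i$.
\end{definition}

Examples are the quotients of $J_0(N)$, and the building blocks of \cite{GQ} over any field
of definition of their endomorphisms. Curves of large genus whose Jacobian has real
multiplication come from two main sources:
\begin{itemize}\itemsep=0pt
\item modular curves, Shimura curves and their quotients;
\item quotients of dihedral and metacyclic covers, such as the curves of Mestre
  \cite{mestre}, Tautz--Top--Verberkmoes \cite{TTV} and Ellenberg \cite{ellenberg}.
\end{itemize}
The second source contains hyperelliptic curves of arbitrarily large genus, but their
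endomorphisms are defined over larger and larger fields. The first gives unbounded genus over
$\Q$, but the curves have large gonality. Indeed, Ogg \cite{ogg} showed by counting
supersingular points that few $X_0(N)$ are hyperelliptic, and Abramovich \cite{abramovich}
deduced from the spectral gap that the gonality of modular curves is at least
$\frac{21}{200}(g-1)$. This bound passes to every curve dominated by some $X_1(N)$
\cite[Proposition 4.4]{BGGP}.

Both arguments need a map from a modular curve, and a curve with modular Jacobian need not
admit one \cite[Remark 1.2]{BGGP}. If the simple factors of the Jacobian have bounded
dimension, then reduction modulo a fixed good prime bounds the genus \cite{serre}, but this
says nothing about simple Jacobians. As far as we know, no bound was available even for the
genus of a hyperelliptic curve over $\Q$ with good reduction at a given prime and Jacobian
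isogenous to a simple factor of some $J_0(N)$.

Our aim is to show that the linear bound is a consequence of the real multiplication itself.
Let $X/K$ be a curve of genus $g\geq2$ and gonality $\gamma$ whose Jacobian has real
multiplication over $K$, and let $q$ be the norm of an unramified prime $\p\nmid6$ at which
$X$ has good reduction. Our main result, Theorem \ref{main-theorem}, is that
\begin{equation}\label{eq:intro}
g<40\,q\,\gamma\,\min(\gamma,10q)\leq 400\,q^2\gamma .
\end{equation}
The same inequality holds for strongly modular Jacobians, with $q$ replaced by a power of it
that depends on the characters of the newforms. For fixed $q$ the bound is linear in $\gamma$,
and for fixed $\gamma$ it is linear in $q$. The two sources above show that neither order of
growth can be improved. It follows that over a given number field there are only finitely many
such curves, \emph{of all genera together}, with bounded gonality and good reduction outside a
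given finite set.

The proof is local at $\p$. Real multiplication implies that the sum of Frobenius and
Verschiebung respects the Hodge filtration. Modulo $p^2$, this becomes a symmetry of the
obstruction to lifting the Frobenius of the curve. A function of small degree turns the
symmetry into the vanishing of a large part of the obstruction, and we show that so much
vanishing is impossible.

Several ingredients are due to others. The use of this obstruction class to study liftings of
Jacobians goes back to Dwork and Ogus \cite{DO}, who considered canonical liftings; see also
\cite{moonen}. Ihara \cite{ihara} studied curves for which the sum of the graph of Frobenius
and its transpose lifts as a \emph{correspondence}. Our hypothesis is the much weaker one that
its action on cohomology respects the Hodge filtration. Lemma \ref{lemma-vanishing} combines
the device of differentiating a lifting of Frobenius, used by Ihara and by Raynaud
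\cite{raynaud}, with an argument of Tango \cite{tango}. We also use the linear analogue of
Kneser's theorem, due to Hou, Leung and Xiang \cite{HLX}.

\subsubsection*{Remark on the hypotheses.}
The curve, and not only its Jacobian, is required to have good reduction at $\p$. We do not
know whether, for a fixed field $K$, there is a bound for $g/\gamma$ that involves no prime at
all. Nor do we know whether the dependence on the characters can be removed in the strongly
modular case.

\section{Modularity and the Hodge filtration}

In this section we isolate the only consequence of modularity that will be used. Let $K_0$ be
a finite unramified extension of $\Q_p$ with residue field $\F_q$, and let $B/K_0$ be an
abelian variety with good reduction. By the comparison with crystalline cohomology \cite{BO},
the $q$-power Frobenius endomorphism of the reduction induces a $K_0$-linear automorphism $F$
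of $H^1_\dR(B/K_0)$. It commutes with homomorphisms defined over $K_0$, and it multiplies the
pairing attached to any polarization over $K_0$ by $q$.

\begin{definition}
The variety $B/K_0$ satisfies the \emph{congruence condition} if $F+qF^{-1}$ preserves the
subspace $H^0(B,\Omega^1)$ of $H^1_\dR(B/K_0)$.
\end{definition}

This condition is invariant under isogeny, and it holds for a product if and only if it holds
for each factor.

\begin{proposition}\label{proposition-RM}
If $B/K_0$ has good reduction and real multiplication over $K_0$, then it satisfies the
congruence condition.
\end{proposition}

\begin{proof}
We may assume that $\End_{K_0}(B)$ contains a totally real field $E$ of degree $\dim B$.
There is an $E$-linear polarization over an algebraic closure \cite[\S1]{rapoport}, and the
sum of its Galois conjugates is one over $K_0$. The module $H^1_\dR(B/K_0)$ is free of rank
two over $E\otimes K_0$, and the pairing of the polarization is the trace of a perfect
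alternating $E\otimes K_0$-bilinear form. Hence the determinant of $F$ over $E\otimes K_0$ is
$q$. By the Cayley--Hamilton theorem $F+qF^{-1}$ belongs to $E\otimes K_0$, which preserves
$H^0(B,\Omega^1)$.
\end{proof}

\begin{proposition}\label{proposition-SM}
Let $B$ be strongly modular over a number field $K$, and let $f_i$ be the newforms that occur
in its $L$-function, with levels $N_i$ and characters $\varepsilon_i$. Let $\p$ be an
unramified prime of $K$ dividing no $N_i$, and let $n\geq1$ satisfy
$\varepsilon_i(\Nm\p)^n=1$ for all $i$. Then $B$ satisfies the congruence condition over the
unramified extension of $K_\p$ of degree $n$.
\end{proposition}

\begin{proof}
By \cite[Propositions 2.3 and 2.4]{GQ} and their proofs, $\Res_{K/\Q}(B)$ is isogenous to a
product of powers of the $A_{f_i}$. Since $B$ is a factor over $K$ of this variety, it is
enough to treat a single $A_f$, with character $\varepsilon$. Let $p$ be the prime below $\p$,
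let $F_p$ be the $p$-power Frobenius of the reduction of $A_f$, and put
$V_p=p\,\varepsilon(p)F_p^{-1}$. By the Eichler--Shimura relation, $F_p+V_p$ and $F_pV_p$ come
from $\End_\Q(A_f)$. Hence so does $F_p^r+V_p^r$ for every $r\geq1$. For $p^r=\Nm\p^n=q$ we
have $\varepsilon(p)^r=1$, and this element is $F+qF^{-1}$.
\end{proof}

\section{Liftings of Frobenius}

From now on $p$ is odd, $K_0$ is as above, and $q=p^f$. Let $\cX$ be a smooth proper curve of
genus $g\geq2$ over the ring of integers of $K_0$. We denote by $C$ its special fiber over
$k=\overline\F_q$, and by $L$ the function field of $C$.

For a divisor $G=\sum G_v\,v$ on $C$, let $\cL(G)$ be the space of functions $h$ with
$\dv h\geq-G$, and let $\Omega(G)$ be the space of differentials $t$ with $\dv t\geq G$.
The Riemann--Roch theorem reads
$$\dim\Omega(G)=\dim\cL(G)+g-1-\deg G.$$
We will use Serre duality in the following form. Let $(\beta_v)$ be a family of elements of
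$L$, with $\beta_v$ regular at $v$ for almost all $v$, such that
$\sum_v\res_v(\beta_vs)=0$ for all $s\in\Omega(G)$. Then there is $u\in L$ with
$\ord_v(\beta_v-u)\geq-G_v$ for all $v$.

Since $C$ is defined over $\F_q$, the $q$-power map of $k$ acts on the coefficients of
functions and differentials, and permutes the points. Call this action $\tau$. For a function
or a differential $t$ we put
$$F^*t=(\tau^{-1}t)^q.$$
This is $k$-linear in $t$. When $t$ is a differential, $F^*t$ is a rational section of
$(\Omega^1)^{\otimes q}$.

\subsection*{The functional $\Lambda$.}
Let $W$ be the ring of Witt vectors of $k$, and fix $x\in L$ with $\dd x\neq0$. Cover $C$ by
affine open sets $U_0,\dots,U_r$, in such a way that on $U_0$ the function $x$ is regular and
$\dd x$ has no zeros. Regard them as open sets of the $p$-adic completion of $\cX_W$, and lift
$x$ to a function $\tilde x$ on $U_0$. On each $U_i$ choose a lifting $\Phi_i$ of the absolute
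$p$-power Frobenius, semilinear over $W$. As $\tilde x$ is an \'etale coordinate, we may
require that $\Phi_0(\tilde x)=\tilde x^p$.

For each point $v$ of $C$ choose $i$ with $v\in U_i$, taking $i=0$ whenever possible, and put
$$a_v=\frac{\Phi_i(\tilde x)-\tilde x^p}{p}\bmod p\ \in L .$$
Almost all $a_v$ are zero. By induction on the number of iterates,
\begin{equation}\label{eq:iterate}
\Phi_i^f(\tilde x)\equiv\tilde x^q+p\,a_v^{q/p}\pmod{p^2}.
\end{equation}

\begin{lemma}\label{lemma-local}
For every $b\in L$ and every point $v$,
$$\ord_v\big(b^px^{p-1}\dd x+\dd(b^pa_v)\big)\geq p\,\ord_v(b\,\dd x).$$
\end{lemma}

\begin{proof}
The reduction of $p^{-1}\Phi_i^*$ is a $p$-semilinear map from the sheaf $\Omega^1_{U_i}$ to
itself. It therefore sends rational differentials of order $n$ at $v$ to differentials of order
at least $pn$. It sends $b\,\dd x$ to $b^p(x^{p-1}\dd x+\dd a_v)$.
\end{proof}

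We define a linear form $\Lambda$ on $H^0(C,(\Omega^1)^{\otimes(q+1)})$ by
$$\Lambda(\sigma)=\sum_v\res_v\Big(a_v^{q/p}\,\frac{\sigma}{(\dd x)^q}\Big).$$
The derivations $(\Phi_i^f-\Phi_j^f)/p\bmod p$ form a cocycle with values in
$(\Omega^1)^{\otimes(-q)}$. Its class is the obstruction to lifting the $q$-power Frobenius to
$\cX_W$ modulo $p^2$. By \eqref{eq:iterate}, $\Lambda$ is the Serre dual of this class.
In particular $\Lambda$ does not depend on the choices made, and it is invariant under the
automorphisms of $\cX$.

\begin{proposition}\label{proposition-symmetry}
Suppose that the Jacobian of $\cX_{K_0}$ satisfies the congruence condition. Then, for all
regular differentials $s,t$ on $C$,
\begin{equation}\label{eq:symmetry}
\Lambda(s\,F^*t)=\Lambda(t\,F^*s).
\end{equation}
\end{proposition}

\begin{proof}
Extend $F$ linearly to $H^1_\dR(\cX_W/W)$, and lift $s,t$ to regular differentials
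$\tilde s,\tilde t$ on $\cX_W$. The cup product $\langle\ ,\ \rangle$ is alternating, the
regular differentials are isotropic for it, and the adjoint of $F$ is $qF^{-1}$. The
congruence condition gives
$$0=\langle\tilde s,(F+qF^{-1})\tilde t\,\rangle
  =\langle\tilde s,F\tilde t\,\rangle-\langle\tilde t,F\tilde s\rangle .$$
It is therefore enough to show that
$\langle\tilde s,F\tilde t\,\rangle\equiv\pm\,p\,\Lambda(s\,F^*t)\pmod{p^2}$, with a sign that
depends only on conventions.

This is a standard computation (cf.\ \cite{DI,DO}). Let $\varphi=F\tau$ be the semilinear map
induced by the absolute $q$-power Frobenius, where $\tau$ acts through $W$. Then
$\varphi(\tilde t)$ is represented by a \v Cech--de Rham cocycle
$\big((\Phi_i^f)^*\tilde t,\ h_{ij}\big)$, with $h_{ij}$ given by Taylor's formula. If
$\tilde t=\tilde b\,\dd\tilde x$, then up to sign
$$h_{i0}=\sum_{n\geq1}\Phi_0^f\Big(\frac{\dd^{n-1}\tilde b}{\dd\tilde x^{n-1}}\Big)
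  \frac{(\Phi_i^f(\tilde x)-\tilde x^q)^n}{n!}.$$
All the $h_{ij}$ are divisible by $p$, and since $p$ is odd the terms with $n\geq2$ vanish
modulo $p^2$. By \eqref{eq:iterate}, the class of $(h_{ij}/p)$ in $H^1(C,\cO)$ is represented
by the family $(a_v^{q/p}b^q)$, where $t=b\,\dd x$. Cup product with $\tilde s$ factors through
$H^1(\cX_W,\cO)$, where it is the pairing of Serre duality. Hence
$$\langle\tilde s,\varphi(\tilde t)\rangle\equiv\pm\,p\sum_v\res_v(a_v^{q/p}b^qs)
  =\pm\,p\,\Lambda(s\,t^q)\pmod{p^2}.$$
Replacing $\tilde t$ by $\tau^{-1}\tilde t$ gives the formula.
\end{proof}

\subsection*{A vanishing lemma.}
The next lemma is a quantitative form of the fact that Frobenius does not lift to a curve of
genus at least two. It will be applied both to $C$ and to a covering of $C$, so we state it for
an arbitrary curve.

\begin{lemma}\label{lemma-vanishing}
Let $C'/k$ be a curve of genus $g'\geq1$. Let $x,b,u\in k(C')$ with $\dd x\neq0$, and let $H$
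and $Z\geq0$ be divisors on $C'$. Suppose that for every point $v$ there is $e_v\in k(C')$ with
\begin{enumerate}\itemsep=0pt
\item $\ord_v(b^px^{p-1}\dd x+\dd e_v)\geq pH_v$,
\item $\ord_v(e_v^{q/p}-u)\geq qH_v-Z_v$.
\end{enumerate}
If $p\big(\deg H-\frac2q\deg Z\big)>2g'-2$, then $b=0$.
\end{lemma}

\begin{proof}
First a remark on derivatives. If $\ord_vh\geq n-c$, with $p\mid n$ and $c\geq0$ an integer,
then $\ord_v\dd h\geq n-2c$. For $c\geq1$ this is clear, and for $c=0$ it holds because the
$n$-th power of a uniformizer has zero differential.

Put $Z_i=\lfloor Z/p^i\rfloor$. We claim that for $0\leq i\leq f-1$ there is a function $u_i$
with
$$\ord_v\big(e_v^{q/p^{i+1}}-u_i\big)\geq (q/p^i)H_v-Z_{i,v}\qquad\text{for all }v.$$
Take $u_0=u$. Note that for $i\leq f-1$
\begin{equation}\label{eq:degree}
\deg\big((q/p^i)H-2Z_i\big)\geq\frac q{p^i}\Big(\deg H-\frac2q\deg Z\Big)>2g'-2 .
\end{equation}
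If $i<f-1$, then $e_v^{q/p^{i+1}}$ is a $p$-th power, and the remark gives
$\dv(\dd u_i)\geq(q/p^i)H-2Z_i$. By \eqref{eq:degree} we have $\dd u_i=0$. So
$u_i=u_{i+1}^p$ for some function $u_{i+1}$, and taking $p$-th roots proves the claim for
$i+1$.

For $i=f-1$, the remark gives $\ord_v(\dd e_v-\dd u_{f-1})\geq pH_v-2Z_{f-1,v}$. Together with
(1), this shows that the differential $\theta=b^px^{p-1}\dd x+\dd u_{f-1}$ satisfies
$\dv\theta\geq pH-2Z_{f-1}$. By \eqref{eq:degree} it is zero. But the Cartier operator sends
$\theta$ to $b\,\dd x$.
\end{proof}

\section{Pencils of small degree}

We keep the notation of the previous section, and we assume that the Jacobian of $\cX_{K_0}$
satisfies the congruence condition. Let $d$ be the degree of the function $x$. Put $x_1=F^*x$
and $x_2=F^*x_1$, and let $A,A_1,A_2$ be the polar divisors of $x,x_1,x_2$. Their degrees are
$d$, $qd$ and $q^2d$. We define
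$$z=x_2-x,\qquad Z=\dv z+A+A_2,\qquad D=\tau^{-1}A_1 .$$
The function $z$ is nonzero, because $\dd z=-\dd x$. The divisors $Z$ and $D$ are effective, of
degrees $(q^2+1)d$ and $qd$. If $x$ is defined over $\F_q$, then $z=x^{q^2}-x$ and $Z$ is the
inverse image of $\PP^1(\F_{q^2})$. This divisor plays the part of the supersingular points in
Ogg's argument.

\begin{proposition}\label{proposition-identity}
For all $s\in\Omega(A)$ and $t\in\Omega(D)$ one has $\Lambda(z\,s\,t^q)=0$.
\end{proposition}

\begin{proof}
Put $t'=\tau t$, so that $t'\in\Omega(A_1)$ and $F^*t'=t^q$. The differentials $s$, $xs$, $t'$
and $x_1t'$ are regular. Applying \eqref{eq:symmetry} twice,
\begin{align*}
\Lambda(x_2\,s\,F^*t')&=\Lambda\big(s\,F^*(x_1t')\big)=\Lambda(x_1t'\,F^*s)\\
&=\Lambda\big(t'\,F^*(xs)\big)=\Lambda(x\,s\,F^*t').\qedhere
\end{align*}
\end{proof}

\subsection*{The map $\rho$.}
By Proposition \ref{proposition-identity} and Serre duality, for every
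$t=b\,\dd x\in\Omega(D)$ there is a function $u(t)\in L$ such that
\begin{equation}\label{eq:u}
\ord_v\big(z\,a_v^{q/p}b^q-u(t)\big)\geq-A_v\qquad\text{for all }v.
\end{equation}
Choosing $u(t)$ for $t$ in a basis, we may assume that $u$ is $q$-semilinear. Fix an integer
$m\geq1$ and put $M=\Omega(D+mA)$. For $w\in M$ the differentials $w,xw,\dots,x^mw$ belong to
$\Omega(D)$, and we define
$$\rho(w)=u(x^mw)-x^{qm}u(w).$$
Let $R\subseteq L$ be the $k(x)$-vector space spanned by $\cL((q+1)A)$ and the function
$\tau^{-2}x$, and let $N=\dim_{k(x)}R$.

\begin{lemma}\label{lemma-image}
The image $\rho(M)$ is contained in $R$, and its dimension over $k$ is at most $N(qm+2)$.
\end{lemma}

\begin{proof}
For $t\in\Omega(D+A)$, comparing \eqref{eq:u} for $t$ and for $xt$ shows that
$u(xt)-x^qu(t)\in\cL((q+1)A)$. Hence
$$\rho(w)=\sum_{j=0}^{m-1}x^{q(m-1-j)}\big(u(x^{j+1}w)-x^qu(x^jw)\big)$$
belongs to $R\cap\cL((qm+1)A)$. The local sections of $x_*\cO_C$ that lie in $R$ form a vector
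bundle $\bigoplus_{i=1}^N\cO(n_i)$ on $\PP^1$. All $n_i$ are at most $0$, since $\cL(-A)=0$.
Thus $\dim_k\big(R\cap\cL(jA)\big)\leq N(j+1)$ for every $j\geq0$.
\end{proof}

On the other hand, for large $m$ the function $\rho(w)$ determines $w$, and it does so
compatibly with subfields.

\begin{proposition}\label{proposition-detection}
Suppose that $p\,d\,(m-2q-2/q)>4g-4+2d$. Then:
\begin{enumerate}\itemsep=0pt
\item[(a)] $\rho$ is injective on $M$.
\item[(b)] If $L_0$ is a subfield of $L$ containing $k(x,z)$, and $w\in M$ satisfies
  $\rho(w)\in L_0$, then $w\in L_0\,\dd x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=b\,\dd x\in M$ and put $e_v=b^pa_v$. By Lemma \ref{lemma-local},
\begin{equation}\label{eq:first}
\ord_v(b^px^{p-1}\dd x+\dd e_v)\geq pmA_v .
\end{equation}
Put $\eta_v=\rho(w)/(zx^{qm})$ if $v$ is a pole of $x$, and $\eta_v=0$ otherwise. Then
\begin{equation}\label{eq:second}
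\ord_v\big(e_v^{q/p}-u(w)/z-\eta_v\big)\geq qmA_v-Z_v .
\end{equation}
Indeed, at a pole of $x$ take \eqref{eq:u} for $t=x^mw$ and divide by $zx^{qm}$. At the other
points take it for $t=w$ and divide by $z$. In both cases use that $A+\dv z\leq Z$.

If $\rho(w)=0$, Lemma \ref{lemma-vanishing} applies on $C$ with $H=mA$, because
$p\big(\deg H-\frac2q\deg Z\big)=p\,d\,(m-2q-2/q)$. It gives $b=0$, which proves (a).

For (b), note that $L/L_0$ is separable, since $L/k(x)$ is. Let $\iota$ be an $L_0$-embedding
of $L$ in a separable closure of $L$. We have to show that $\iota(b)=b$. Let $C'$ be the curve
with function field $L\cdot\iota(L)$. It has two separable maps $\pi_1,\pi_2\colon C'\to C$ of
the same degree $n'$, and $\pi_1^*=\pi_2^*$ on $L_0$. We identify $L_0$ with its image. As $x$,
$z$ and $x_2=x+z$ lie in $L_0$, we have $\pi_1^*A=\pi_2^*A$ and $\pi_1^*Z=\pi_2^*Z$.

We bound the genus $g'$ of $C'$. Let $v$ be a point of $C'$, with images $v_1$ and $v_2$.
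Let $y$ be a uniformizer at $v_2$, and let $P$ be its minimal polynomial over the completion of
$k(x)$. The different of $x\colon C\to\PP^1$ at $v_2$ is generated by $P'(y)$. The element $y$
also generates the completion at $v$ over the completion at $v_1$, with minimal polynomial
dividing $P$. So the different of $\pi_1$ at $v$ divides $P'(y)$. Since the different of $x$
has degree $2g-2+2d$, the Hurwitz formula for $\pi_1$ gives
$$2g'-2\leq n'(4g-4+2d).$$

Now put
$$b'=\pi_1^*b-\pi_2^*b,\qquad e'_v=\pi_1^*e_{v_1}-\pi_2^*e_{v_2},\qquad
  u'=\big(\pi_1^*u(w)-\pi_2^*u(w)\big)/z .$$
Pull back \eqref{eq:first} and \eqref{eq:second} by $\pi_1$ and by $\pi_2$, and subtract.
The point $v_1$ is a pole of $x$ if and only if $v_2$ is, and $\rho(w)/(zx^{qm})$ lies in
$L_0$, so the terms $\eta_{v_1}$ and $\eta_{v_2}$ cancel. Hence $b'$, $e'_v$ and $u'$ satisfy
conditions (1) and (2) of Lemma \ref{lemma-vanishing} on $C'$, for the divisors $m\pi_1^*A$ and
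$\pi_1^*Z$. The numerical condition holds because
$$n'p\,d\,(m-2q-2/q)>n'(4g-4+2d)\geq2g'-2.$$
Therefore $b'=0$.
\end{proof}

\subsection*{Products of subspaces.}
For $k(x)$-subspaces $S,T$ of $L$, let $ST$ denote the span of the products of their elements.
We will use the following theorem of Hou, Leung and Xiang (\cite{HLX}; see also
\cite[\S1]{BSZ}). If $S$ and $T$ are nonzero subspaces of a finite separable field extension,
and $\Sigma=\{h: hST\subseteq ST\}$ is the field that stabilizes $ST$, then
\begin{equation}\label{eq:kneser}
\dim ST\geq\dim S+\dim T-\dim\Sigma .
\end{equation}

\begin{lemma}\label{lemma-field}
Let $\nu\geq1$ be an integer with $\nu\geq d$ or $(\nu+1)N>2d$. Then $R^\nu$ is a field.
\end{lemma}

\begin{proof}
Since $1\in R$, the spaces $R^j$ form an increasing chain, which is constant from its first
repetition on. As $[L:k(x)]=d$, the space $R^\nu$ is a subalgebra of $L$ when $\nu\geq d$, and
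hence a field.

In the other case, let $\Sigma$ be the stabilizer of $R^\nu$ and put $S=\Sigma R$. Then
$S^\nu=R^\nu$, and $\Sigma$ is the stabilizer of $S^j$ for all $1\leq j\leq\nu$. If
$S\neq\Sigma$, then $\dim S\geq2\dim\Sigma$, and repeated use of \eqref{eq:kneser} gives
$$\dim S^\nu\geq\tfrac12(\nu+1)\dim S\geq\tfrac12(\nu+1)N>d,$$
which is absurd. So $S=\Sigma$ and $R^\nu=\Sigma$.
\end{proof}

\section{Curves with modular Jacobian}

We first prove the local form of the main theorem, which bounds the gonality of the special
fiber.

\begin{theorem}\label{local-theorem}
Let $p\geq5$, and let $K_0/\Q_p$ be unramified with residue field $\F_q$. Let $X/K_0$ be a
curve of genus $g\geq2$ with good reduction whose Jacobian satisfies the congruence condition.
If the reduction of $X$ has gonality $d$, then
$$g<40\,q\,d\,\min(d,10q).$$
\end{theorem}

\begin{proof}
Let $x\in L$ have degree $d$. By minimality it is not a $p$-th power, so $\dd x\neq0$ and the
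previous section applies. Put $\nu=\min(d,10q)$ and $\delta=\nu qd$, and suppose that
$g\geq40\delta$. Note that $d\geq2$, $\nu\geq2$ and $\delta\geq20$.

Let $m$ be the least integer with $md\geq\frac45g+(2q+1)d$. As $q\geq p\geq5$,
$$p\,d\,(m-2q-2/q)\geq4g+3d,$$
so Proposition \ref{proposition-detection} applies. Also
$md<\frac45g+\frac{12}5qd\leq\frac45g+\frac65\delta$. This and the Riemann--Roch theorem give
\begin{equation}\label{eq:room}
g-1-md>6\delta+3,\qquad\dim M\geq g-md-qd>5\delta .
\end{equation}

We claim that $L_0=R^\nu$ is a field. If $\nu=d$ this is Lemma \ref{lemma-field}. Otherwise
$\nu=10q$ and $g\geq2000\,qd$, so that
$$\dim M>\frac g5-\frac{17}5qd>\frac g6,\qquad
  qm+2<\frac{4qg}{5d}+\frac{12}5q^2+2<\frac{5qg}{6d}.$$
Since $\rho$ is injective, Lemma \ref{lemma-image} gives $N>d/(5q)$. Then $(\nu+1)N>2d$, and
Lemma \ref{lemma-field} applies again.

The field $L_0$ contains $k(x)$ and $\rho(M)$. It also contains $z=(\tau^{-2}x)^{q^2}-x$.
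By Proposition \ref{proposition-detection}(b),
\begin{equation}\label{eq:contained}
M\subseteq L_0\,\dd x .
\end{equation}
We will see that $M$ is too large for this to hold. Let $Y$ be the curve with function field
$L_0$, and let $n=[L:L_0]$. Put $E=\nu\big((q+1)A+\tau^{-2}A\big)$, so that
$$\deg(D+E)=qd+\nu(q+2)d\leq2\delta .$$
By the definition of $R$, the field $L_0$ has a basis $h_1,\dots,h_{d/n}$ over $k(x)$ contained
in $\cL(E)$.

Suppose first that $n\leq2$. Let $E_Y$ be the least effective divisor on $Y$ that bounds the
poles of all the $h_i$. Its inverse image on $C$ is at most $E$. The bundle $x_*\cO_Y(E_Y)$ on
$\PP^1$ is generically generated by its global sections, so its $H^1$ vanishes. By the
Riemann--Roch theorem, the genus of $Y$ is then at most $\deg E_Y\leq2\delta$. The map
$C\to Y$ is tame, so a differential on $Y$ that becomes regular on $C$ is regular on $Y$.
Thus \eqref{eq:contained} gives $\dim M\leq2\delta$, contrary to \eqref{eq:room}.

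Suppose now that $n\geq3$, and fix a nonzero $w_0\in M$. By \eqref{eq:contained}, the quotients
$w/w_0$ with $w\in M$ are functions on $Y$. Their poles on $C$ are bounded by the effective
divisor $\dv w_0-mA$. So their poles on $Y$ are bounded by an effective divisor of degree at
most $(2g-2-md)/n$, and
$$\dim M\leq1+\frac{2g-2-md}n .$$
On the other hand, the functions $x^jh_i$ with $0\leq j<m$ are linearly independent elements of
$\cL(D+E+mA)$. Hence
$$\dim M\geq\dim\Omega(D+E+mA)\geq\frac{md}n+g-1-md-2\delta .$$
The two inequalities give $(1-2/n)(g-1-md)\leq2\delta+1$. As $1-2/n\geq1/3$, this again
contradicts \eqref{eq:room}.
\end{proof}

The main result now follows.

\begin{theorem}\label{main-theorem}
Let $X$ be a curve of genus $g\geq2$ and gonality $\gamma$ over a number field $K$, with good
reduction at an unramified prime $\p\nmid6$. Assume one of the following.
\begin{enumerate}\itemsep=0pt
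\item $\Jac(X)$ has real multiplication over $K$. In this case put $q=\Nm\p$.
\item $\Jac(X)$ is strongly modular over $K$, and its newforms have levels prime to $\p$ and
  characters $\varepsilon_i$. In this case put $q=\Nm\p^n$, where $n\geq1$ satisfies
  $\varepsilon_i(\Nm\p)^n=1$ for all $i$.
\end{enumerate}
Then $g<40\,q\,\gamma\,\min(\gamma,10q)$. In particular $\gamma>g/(400q^2)$.
\end{theorem}

\begin{proof}
By Propositions \ref{proposition-RM} and \ref{proposition-SM}, Theorem \ref{local-theorem}
applies over the unramified extension of $K_\p$ with residue field $\F_q$. A line bundle of
degree $\gamma$ with two independent sections is defined over a finite extension of this field.
It extends to the smooth model, and by semicontinuity it has two independent sections on the
special fiber. Hence $d\leq\gamma$.
\end{proof}

\subsection*{Some consequences.}
The first consequence is a finiteness theorem of Shafarevich type in which the genus is not
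fixed.

\begin{corollary}\label{corollary-finiteness}
Let $K$ be a number field, $S$ a finite set of primes of $K$, and $\gamma\geq2$. Up to
isomorphism, there are only finitely many curves over $K$ of genus at least two and gonality at
most $\gamma$, with good reduction outside $S$, whose Jacobian has real multiplication
over~$K$.
\end{corollary}

\begin{proof}
Theorem \ref{main-theorem}, applied at one unramified prime $\p\nmid6$ outside $S$, bounds the
genus. For each genus there are finitely many curves with good reduction outside $S$, by
Faltings's theorem \cite{faltings}.
\end{proof}

The second concerns fields of definition. It applies in particular to Jacobians that are
building blocks.

\begin{corollary}
Let $X/\Q$ be a curve of genus $g\geq2$ and gonality $\gamma$, with good reduction at a prime
$p\geq5$, whose Jacobian has real multiplication over $\Qb$. Let $K$ be the field of definition
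of the endomorphisms of $\Jac(X)$. Then the residue degree $f$ of $p$ in $K$ satisfies
$p^f>g/(40\gamma^2)$.
\end{corollary}

\begin{proof}
Inertia at $p$ acts trivially on the $\ell$-adic Tate module for $\ell\neq p$, and hence on the
endomorphisms. So $p$ is unramified in $K$, and Theorem \ref{main-theorem} applies over $K$.
\end{proof}

We note that Theorem \ref{local-theorem} also says something about modular curves themselves.
For $p\nmid6N$, it shows that the gonality of $X_0(N)$ over $\overline\F_p$ exceeds
$g/(400p^2)$. The bound in \cite{poonen} grows like the square root of the index, and it is
suggested there that a linear bound should hold.

\section{Hyperelliptic curves}

For hyperelliptic curves, Proposition \ref{proposition-identity} shows that $\Lambda$ is
supported on the divisor $Z$. This gives a much better constant, and it allows $p=3$.

\begin{theorem}\label{theorem-hyperelliptic}
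Let $p$ be odd, and let $K_0/\Q_p$ be unramified with residue field $\F_q$. Let $X/K_0$ be a
hyperelliptic curve of genus $g\geq2$ with good reduction whose Jacobian satisfies the
congruence condition. Then
$$g\leq1+\frac{2p}{p-1}\Big(q+\frac1q\Big).$$
\end{theorem}

\begin{proof}
We may assume that $g\geq q+1$. The hyperelliptic involution extends to the smooth model $\cX$
and acts as $-1$ on its regular differentials. So the quotient of the special fiber has genus
zero, and is a projective line over $\F_q$. Thus $C$ has an equation $y^2=P(x)$ over $\F_q$.
We apply Section 4 to this function $x$. Then $d=2$, $D=qA$ and $z=x^{q^2}-x$. The differential
$w=\dd x/y$ has divisor $H=(g-1)A$.

The sections of $(\Omega^1)^{\otimes(q+1)}$ that vanish on $Z$ are the $z\,h\,w^{q+1}$ with
$$h\in\cL(lA),\qquad l=(q+1)(g-1)-q^2-1 .$$
We claim that $\Lambda$ vanishes on all of them. Both $\Lambda$ and $zw^{q+1}$ are invariant
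under the involution, so it is enough to consider invariant $h$. These are the polynomials in
$x$ of degree at most $l$. Proposition \ref{proposition-identity}, for $s=x^iw$ and $t=x^jw$,
gives
$$\Lambda(z\,x^{i+qj}w^{q+1})=0\qquad\text{for}\quad 0\leq i\leq g-2,\quad0\leq j\leq g-1-q .$$
Since $g-1\geq q$, the exponents $i+qj$ take every value from $0$ to $l$. This proves the claim.

Put $b=1/y$ and $e_v=b^pa_v$. The claim says that $\sum_v\res_v(e_v^{q/p}s)=0$ for all
$s\in\Omega(Z-qH)$. By Serre duality there is a function $u$ satisfying condition (2) of
Lemma \ref{lemma-vanishing}. Condition (1) holds by Lemma \ref{lemma-local}. As $b\neq0$, the
numerical condition of Lemma \ref{lemma-vanishing} must fail:
$$p\Big(2g-2-\frac{4(q^2+1)}q\Big)\leq2g-2 .$$
This is the stated inequality.
\end{proof}

For $q=p$ the inequality reads $(p-1)(g-1)\leq2(p^2+1)$. This is what one obtains for a
hyperelliptic $X_0(N)$ by observing, as Ogg does, that it has at least $(p-1)(g-1)$
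supersingular points and at most $2(p^2+1)$ points over $\F_{p^2}$. Here it holds with no moduli
interpretation at hand. Together with Proposition \ref{proposition-RM} it gives the following.

\begin{corollary}
Let $X/\Q$ be a hyperelliptic curve of genus $g$ whose Jacobian is isogenous to a product of
varieties $A_f$, with $f$ of trivial character. If $X$ has good reduction at an odd prime $p$,
then $g\leq11$ for $p=3$, $g\leq14$ for $p=5$, and $g\leq2p+3$ for $p\geq7$.
\end{corollary}

\subsection*{An example: the Chebyshev curves.}
Let $n\geq5$ be odd, and let $T_n$ be the polynomial defined by
$T_n(\xi+\xi^{-1})=\xi^n+\xi^{-n}$. The curve
$$X_n\colon\quad y^2=T_n(x)$$
has genus $(n-1)/2$ and good reduction at the primes not dividing $2n$. As in \cite{TTV}, its
Jacobian has real multiplication over $\Q(\zeta)$, where $\zeta$ is a primitive $n$-th root of
unity. Indeed, the substitutions $\xi\mapsto\zeta^{\pm1}\xi$ on the double cover
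$y^2=\xi^n+\xi^{-n}$ add up to an endomorphism of $\Jac(X_n)$. The differentials
$$(\xi^j-\xi^{-j})\frac{\dd\xi}{\xi y},\qquad1\leq j\leq(n-1)/2,$$
are a basis of eigenvectors for it, with the distinct real eigenvalues $\zeta^j+\zeta^{-j}$.

Take a prime $p\geq11$ with $p\equiv3\pmod4$, and put $n=(p-1)/2$. Then $p$ splits completely
in $\Q(\zeta)$, so $q=p$, while $g=(p-3)/4$. Thus the linear dependence on $q$ in
\eqref{eq:intro} and in Theorem \ref{theorem-hyperelliptic} cannot be improved.

These curves also show that in Corollary \ref{corollary-finiteness} the real multiplication
has to be defined over $K$. The curves $X_{3^r}$ are hyperelliptic over $\Q$, with good
reduction outside $\{2,3\}$ and real multiplication over $\Qb$, and their genus is unbounded.
Finally, the curves $X_0(2^r)$ show that the bound on the gonality cannot be dropped from that
corollary.

\end{document}
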